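\documentclass[11pt]{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\bfr}{\mathfrak{b}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\bf\LARGE Curvature growth of complete bounded\\[1mm] minimal surfaces in $\R^3$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\bigskip

\begin{quote}
{\small
\noindent{\bf Abstract}\ We find the critical growth exponent for the Gauss curvature $K$ of a complete bounded minimal surface in $\R^3$, which answers a question of Yau up to a logarithmic factor. Let $r$ be the intrinsic distance to a point. A complete minimal surface with $|K|=O(r^4\log^2r)$ is unbounded, while the unit ball contains complete properly immersed minimal surfaces with $|K|=O(r^4\log^{6+\varepsilon}r)$. The critical exponent with respect to the distance to the boundary sphere is also four.

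\smallskip
\noindent{\bf Keywords}\ Minimal surfaces, Calabi--Yau problem, Gauss curvature, tangent nets.

\smallskip
\noindent{\bf Mathematics Subject Classification (2020)}\ 53A10, 53C42, 53C21.
}
\end{quote}

\section{Introduction}\label{sec:intro}

Let $\Sigma$ be a connected surface without boundary. A minimal immersion $X\colon\Sigma\to\R^3$ is {\em complete} when its induced metric is complete, and {\em bounded} when $X(\Sigma)$ is a bounded set. It is {\em proper} in the open unit ball $\B$ when $X(\Sigma)\subset\B$ and $|X|\to1$ along every divergent sequence of $\Sigma$. We write $K\le0$ for the Gauss curvature and $r$ for the intrinsic distance to a fixed point of $\Sigma$.

Calabi conjectured that complete minimal surfaces are unbounded. Nadirashvili \cite{N} disproved this in 1996, and Mart\'in and Morales \cite{MM} obtained examples which are proper in any convex domain. In 2000, Yau \cite{Y} raised three specific questions about complete minimal surfaces in the ball. He asked whether they can be embedded, whether their spectrum is discrete and, given that their curvature has to blow up, what their precise asymptotic behaviour at the ends is. For the first question we refer to Colding and Minicozzi \cite{CM} and Meeks, P\'erez, and Ros \cite{MPR}, and for the second to Bessa, Jorge, and Montenegro \cite{BJM}. We deal with the third one in the following form: {\em how fast must the curvature grow?}

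The known lower bounds come from maximum principles at infinity. The curvature of a complete bounded minimal surface is unbounded by Omori \cite{O} and Jorge and Xavier \cite{JX}, and it is not $O(r^2\log^2r)$ by Chen and Xin \cite{CX}. Later refinements add iterated logarithms but keep the exponent $2$; see Pigola, Rigoli, and Setti \cite{PRS}. On the side of existence, one can now control the conformal structure, the boundary, and the symmetries of the examples \cite{ADFL,AF}; see also \cite{CMM} for recent work on area growth. We know of no example that comes with an explicit upper bound for $|K|$.

We show that the critical exponent is $4$.

\begin{thm}\label{th:main}
\begin{enumerate}[\rm (i)]
\item A complete minimal surface in $\R^3$ with $|K|=O(r^4\log^2r)$ as $r\to\infty$ is unbounded.
\item For every $\varepsilon>0$ there is a complete minimal surface, properly immersed in $\B$, with $|K|=O(r^4\log^{6+\varepsilon}r)$ as $r\to\infty$.
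\end{enumerate}
\end{thm}

For a proper surface in $\B$ one may also approach the ends by means of the distance $\delta=1-|X|$ to the boundary sphere. The exponent turns out to be the same.

\begin{thm}\label{th:ext}
Let $\varepsilon>0$. Among the complete minimal surfaces properly immersed in $\B$,
\begin{enumerate}[\rm (i)]
\item none satisfies $|K|=O(\delta^{-4}|\log\delta|^{-6-\varepsilon})$ as $\delta\to0$, and
\item some satisfy $|K|=O(\delta^{-4}|\log\delta|^{2+\varepsilon})$ as $\delta\to0$.
\end{enumerate}
\end{thm}

Our examples have genus zero and infinitely many ends. If properness is not required, the topology plays no role.

\begin{cor}
Let $\alpha\in\R$. A complete bounded minimal surface in $\R^3$ with $|K|=O(r^\alpha)$ exists if and only if $\alpha>4$. In that case it can be chosen simply connected.
\end{cor}

\begin{proof}
The first assertion is contained in Theorem \ref{th:main}. Passing to the universal covering preserves $K$ and does not decrease $r$.
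\end{proof}

The construction is based on the {\em tangent nets} of Alarc\'on and L\'opez \cite{AL}. In order to produce complete bounded embedded complex curves in $\C^2$, they extend a compact curve inside a thin neighborhood of finitely many hyperplanes tangent to a convex body. By Pythagoras' theorem, a length $\rho$ is then gained at the price of enlarging the body by about $\rho^2$, a balance which goes back to \cite{N}. They also let the topology grow at each step. Their extension relies on the theorems of Runge and Mergelyan and carries no curvature estimate.

We make the extension along a net explicit. Given a surface whose boundary is close to a sphere, we add a row of catenoidal ends along the boundary, and we make the surface wind rapidly beyond that row. The ends and the winding sheet have radius $\rho$ and lie within $o(\rho^2)$ of the tangent planes. The necks have size $\rho^2$ up to logarithms, and this is the smallest scale which occurs. One can iterate with $\rho$ close to $1/r$, whence $|K|$ is close to $r^4$. The deformation is written with spinors \cite{KS}. Its oscillating term is of the kind used in the Riemann--Hilbert method \cite{ADFL}, and the periods are closed by adjusting the necks, in the spirit of Traizet \cite{T}. The recursion is carried out in Sec.\ \ref{sec:examples} and its inductive step is proved in Sec.\ \ref{sec:step}.

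The lower bounds, proved in Sec.\ \ref{sec:lower}, show that these proportions cannot be improved. A surface whose radius of curvature is much larger than $\rho^2$, and which comes within $\rho^2$ of a supporting plane, is almost flat over a distance comparable to $\rho$. It therefore moves away from the sphere as a tangent plane does. The key is a gradient estimate (Lemma \ref{lem:grad}) which gives a quantitative form of Xavier's half-space theorem \cite{X}.

The exact power of the logarithm is not determined here.

\begin{question}
What is the infimum of the numbers $\beta$ for which some complete bounded minimal surface in $\R^3$ has $|K|=O(r^4\log^\beta r)$? By Theorem \ref{th:main}, it lies in $[2,6]$.
\end{question}

The construction only uses rational functions and Brouwer's fixed point theorem. The lower bounds use two classical estimates, due to Cheng and Yau and to Schoen, which are stated in Sec.\ \ref{sec:lower}.

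\section{Preliminaries}\label{sec:prelim}

We put $\kappa=\sqrt{-K}$ and $\widehat\C=\C\cup\{\infty\}$. The inner product of $\R^3$ is extended bilinearly to $\C^3$.

\subsection{Spinors}

For $s=(s^1,s^2)\in\C^2$ set
\[
Q(s)=\big((s^1)^2-(s^2)^2,\ i((s^1)^2+(s^2)^2),\ 2s^1s^2\big),\qquad \hat s=(-\overline{s^2},\overline{s^1}),
\]
and let $Q(\cdot,\cdot)$ be the symmetric bilinear map with $Q(s,s)=Q(s)$. One has $|\Re(\zeta Q(s))|=|\zeta||s|^2$ for $\zeta\in\C$. If $s\neq0$, then $\nu(s)=Q(s,\hat s)/|s|^2$ is a {\em real} unit vector, orthogonal to $Q(s)$ and $Q(\hat s)$. If $|U|=1$, then $\{U,\hat U\}$ is a unitary basis, and for $s=AU+B\hat U\ne0$ we have
\begin{equation}\label{eq:frame}
\begin{gathered}
Q(s)=A^2Q(U)+2AB\,\nu(U)+B^2Q(\hat U),\\
|\nu(s)-\nu(U)|=2|B|/|s|,\qquad |\nu(s)+\nu(U)|=2|A|/|s|.
\end{gathered}
\end{equation}
For a unit vector $e\in\R^3$, let $\Pi(e)$ be the orthogonal projection of $\C^2$ onto the complex line $\nu^{-1}(e)\cup\{0\}$. It is an affine function of $e$.

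A {\em spinor} on a region of $\widehat\C$ containing $\infty$ will be a $\C^2$-valued holomorphic map $s$ with a simple zero at $\infty$ and no other zeros. It is {\em exact} if $\Re(Q(s)dt)$ has no periods. In that case $\Re\int Q(s)\,dt$ is a conformal minimal immersion, also at $\infty$. Its unit normal is $\nu(s)$, its length element is $|s|^2|dt|$, and
\begin{equation}\label{eq:kappa}
\kappa=2|\det(s,s')|/|s|^4\le 2|s'|/|s|^3.
\end{equation}

\subsection{A tree of circles}\label{ss:tree}

Until the end of Sec.\ \ref{sec:step} we fix positive numbers $\rho_k$, $k\ge0$, with
\begin{equation}\label{eq:rho}
\rho_k/2\le\rho_{k+1}\le\rho_k,\qquad \sum_k\rho_k=\infty,\qquad \sum_k\rho_k^2\le\varepsilon_0^2,
\end{equation}
where $\varepsilon_0$ is a small absolute constant. In these sections the constants implied by $\lesssim$, $\asymp$, and $O(\cdot)$ are absolute, unless otherwise stated. The symbol $o(1)$ stands for a quantity which tends to $0$ with $\varepsilon_0$, uniformly in all other data. Define
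\[
\begin{gathered}
R_k^2=1-\sum_{j\ge k}\rho_j^2,\qquad L_k=\log(1/\rho_k),\qquad \Lambda_k=\log L_k,\\
M_k=\lceil L_k\Lambda_k^2/\rho_k\rceil,\qquad \sigma_k=\rho_k/M_k,\qquad T_k=\tfrac12\log(2M_k/\Lambda_k^2).
\end{gathered}
\]
We omit the index $k$ when it is clear. The sequences $\Lambda_k$ and $M_k$ are nondecreasing, and
\begin{equation}\label{eq:sizes}
\frac1\Lambda=o(1),\quad M\le\rho^{-2},\quad \frac LM\le\frac{\rho}{\Lambda^2},\quad \sigma\Lambda L=o(\rho^2),\quad k+1\le\rho_k^{-2},\quad \sum_kM_k^{-2}\le1.
\end{equation}

A {\em marked circle} $\Gamma=(c,b,n)$ is the circle $|t-c|=b$ together with a positive integer $n$. We attach to it the length $\ell=\ell_\Gamma=b/n$ and the coordinates
\[
z=\frac{b}{t-c}=e^{w/n},\qquad w\in\C/2\pi i n\mathbb Z.
\]
For $x\in\R$, let $D_\Gamma(x)$ be the open disc $\{\Re w>x\}\cup\{c\}$. The {\em collar} of $\Gamma$ is $\{|\Re w|\le1\}$.

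The only circle of generation $0$ is $(0,1,1)$. If $\Gamma=(c,b,n)$ has generation $k$, we set
\[
N=nM,\qquad \tau=Mw,\qquad Z=e^\tau=z^N,\qquad h=\ell/M.
\]
The $2N$ points $t_j\in\Gamma$ where $Z=\pm1$ are the {\em nodes} of $\Gamma$, and they are said to have generation $k$. Their coordinates $\tau_j$ lie in $\pi i\mathbb Z$, and consecutive nodes are at distance $(\pi+o(1))h$. The {\em children} of $\Gamma$, which have generation $k+1$, are the {\em small} circles $(t_j,h/M,1)$ and the {\em central} circle $(c,be^{-T/N},N)$. The $w$-coordinate of the latter is $\tau-T$.

The discs $D_{\Gamma'}(-2)$ of the children $\Gamma'$ of $\Gamma$ are pairwise disjoint and lie in $D_\Gamma(-1/2)$. Moreover,
\begin{equation}\label{eq:ell}
\ell/M^2\le\ell_{\Gamma'}\le\ell/M.
\end{equation}
By induction, the discs $D_\Gamma(-2)$ of one generation are pairwise disjoint. Taking unions over the circles of generation $k$, put
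\[
\Kc_k=\widehat\C\setminus\bigcup D_\Gamma(-1),\qquad \Wc_k=\widehat\C\setminus\bigcup D_\Gamma(1).
\]
Then $\Kc_k\subset\Kc_{k+1}^\circ\subset\Wc_{k+1}\subset\Wc_k$. Our surfaces will be parametrized by the domain $\Omega=\bigcup_k\Kc_k$.

For $\Gamma$ of generation $k$, let $Y_\Gamma=\overline{D_\Gamma(-1)}\cap\Wc_{k+1}$. This set lies in the collar of $\Gamma$ and contains the collars of its children. It also contains the loops
\[
\gamma_j=\{|t-t_j|=h/\Lambda\}\subset\Kc_{k+1}.
\]
Given $t\in Y_\Gamma$, choose a nearest node $t_j$, so that $|\Im(\tau-\tau_j)|\le\pi/2$, and set
\[
m(t)=1+\Lambda|Z|+|\tau-\tau_j|^{-1}.
\]
On $Y_\Gamma$ we have $\Lambda|Z|\lesssim\sqrt M$ and $|\tau-\tau_j|^{-1}\lesssim M$.

The {\em access path} of $t$ consists of two segments in the $\tau$-plane. It starts on $\{\Re w=-1\}$, follows the nearer of the lines $\Im(\tau-\tau_j)=\pm\pi/2$, and then reaches $t$ with $\Re\tau$ constant. It stays in $Y_\Gamma$, and also in $\Kc_{k+1}$ if $t\in\Kc_{k+1}$. Write $\int$ for the integral along this path and $\int^+$ for the integral along its part in $\{\Re\tau\ge-\Lambda\}$. Direct integration gives
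\begin{equation}\label{eq:path}
\int m^2|d\tau|\lesssim M,\qquad \int^+m\,|d\tau|\lesssim\sqrt M,\qquad \int^+\big(1+|\tau-\tau_j|^{-1}\big)|d\tau|\lesssim L.
\end{equation}

\section{Complete proper minimal surfaces in the ball with controlled curvature}\label{sec:examples}

The existence statements of the introduction are special cases of the next theorem.

\begin{thm}\label{th:ex}
Assume \eqref{eq:rho} with $\varepsilon_0$ small enough. There is a complete proper conformal minimal immersion $X\colon\Omega\to\B$ which satisfies, on $\Kc_{k+1}\setminus\Kc_k$ and for every $k\ge1$,
\begin{enumerate}[\rm (i)]
\item $r\gtrsim\sum_{j<k}\rho_j$, where $r$ is the intrinsic distance to the point $\infty\in\Omega$,
\item $1-|X|^2\lesssim\sum_{j\ge k}\rho_j^2$, and
\item $\kappa\lesssim\rho_k^{-2}L_k\Lambda_k^5$.
\end{enumerate}
\end{thm}

We start from a flat disc. Fix a unit vector $U_0\in\C^2$ and put
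\[
s_0=\sqrt{\rho_0}\,U_0/t,\qquad x_*=(R_0^2-\rho_0^2)^{1/2}\,\nu(U_0).
\]
We look for exact spinors $s_k$ on $\Wc_k$, with immersions $X_k=x_*+\Re\int_\infty^tQ(s_k)\,dt$, such that the following conditions hold for each circle $\Gamma$ of generation $k$.

\begin{enumerate}
\item[(A$_k$)] $\big||X_k|^2-R_k^2\big|\le\rho^2/2$ on $\Gamma$. On the collar of $\Gamma$, for a sign depending only on $\Gamma$,
\[
\rho/100\le\ell|s_k|^2\le100\rho,\qquad \big|\nu(s_k)\mp X_k/|X_k|\big|\le100\rho.
\]
\item[(B$_k$)] $|s_{k+1}-s_k|\le\rho^{10}|s_k|$ and $|X_{k+1}-X_k|\le\rho^7$ on $\Kc_k$.
\item[(C$_k$)] $m/\Lambda\lesssim(\ell/\rho)^{1/2}|s_{k+1}|\lesssim m$ on $Y_\Gamma$, and $|s_{k+1}-s_k|\le|s_k|/2$ on $\{-1\le\Re w\le-1/2\}$.
\item[(D$_k$)] $|X_{k+1}|^2=R_k^2+O(\rho^2)$ on $Y_\Gamma$.
\item[(E$_k$)] For each node $t_j$ of $\Gamma$ there are $\alpha_j,\beta_j\in\C^2$, with $|\alpha_j|\le2$ and $\Lambda/2\le|\beta_j|\le2\Lambda$, such that
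\[
(\ell/\rho)^{1/2}s_{k+1}=\beta_j+\frac{h\,\alpha_j}{t-t_j}+O(1)\quad\text{on }\gamma_j.
\]
\end{enumerate}
Condition (A$_0$) holds because $X_0=x_*-\rho_0\Re(Q(U_0)/t)$.

\begin{lem}[Extension along a tangent net]\label{lem:step}
Let $\varepsilon_0$ be small enough and let $k\ge0$. Suppose that $s_0,\dots,s_k$ satisfy {\rm (A$_g$)} for $g\le k$ and {\rm (B$_g$)--(E$_g$)} for $g<k$. Then there is an exact spinor $s_{k+1}$ on $\Wc_{k+1}$ satisfying {\rm (B$_k$)--(E$_k$)} and {\rm (A$_{k+1}$)}.
\end{lem}

In geometric terms, (A$_k$) says that the surface ends in collars of width about $\rho_k$ which are almost tangent to the sphere of radius $R_k$. The lemma reproduces this situation on the next sphere. Condition (C$_k$) bounds the curvature of the added piece, and (E$_k$) keeps its necks available for closing periods later on. The constants that we obtain in (C$_k$)--(E$_k$) depend only on the numerical bounds in (A$_k$). Those of the previous steps only enter terms which carry a factor $o(1)$, so the constants do not deteriorate with $k$. We postpone the proof to Sec.\ \ref{sec:step}.

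\begin{proof}[Proof of Theorem \ref{th:ex}]
Apply Lemma \ref{lem:step} recursively. By (B$_k$), the spinors converge on $\Omega$ to an exact spinor $s$, with immersion $X=\lim X_k$, and
\begin{equation}\label{eq:limit}
|s-s_k|=o(1)|s_k|,\qquad |X-X_k|\le\rho_k^5\qquad\text{on }\Kc_k.
\end{equation}

\noindent$\bullet$ {\em Completeness.} A path from $\Kc_k$ to $\Omega\setminus\Kc_{k+1}$ crosses one of the annuli $\{-1\le\Re w\le-1/2\}$ of generation $k$. This annulus has width at least $\ell/2$, and on it $|s|^2\gtrsim\rho_k/\ell$ by (A$_k$), (C$_k$), and \eqref{eq:limit}. The crossing thus has length $\gtrsim\rho_k$. Annuli of different generations are disjoint, so (i) holds and $X$ is complete by \eqref{eq:rho}.

\no\noindent$\bullet$ {\em Properness.} By (D$_k$) and \eqref{eq:limit}, $|X|^2=R_k^2+O(\rho_k^2)$ on $\Kc_{k+1}\setminus\Kc_k$. This gives (ii) and shows that $|X|\to1$ along divergent sequences. Since $|X|^2$ is strictly subharmonic, $X(\Omega)\subset\B$.

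\noindent$\bullet$ {\em Curvature.} Let $\Gamma$ have generation $k$, and let $\Gamma'$ run over its children. By \eqref{eq:limit} and the second part of (C$_{k+1}$), we have $|s|\asymp|s_{k+1}|$ on the set $Y_\Gamma\setminus\bigcup D_{\Gamma'}(-1/2)$. Take a point $t\in D_\Gamma(-3/4)\setminus\bigcup D_{\Gamma'}(-3/4)$. The former set contains a disc centered at $t$ on which $m\asymp m(t)$ and whose radius is $\varrho h$, with $\varrho\asymp\min\{1,|\tau-\tau_j|\}\ge1/m(t)$. Now \eqref{eq:kappa}, Cauchy's estimate, and (C$_k$) give
\[
\kappa(t)\lesssim\frac{\ell}{\rho}\cdot\frac{m/(\varrho h)}{(m/\Lambda)^3}\lesssim\frac{M\Lambda^3}{\rho}\lesssim\frac{L\Lambda^5}{\rho^2}.
\]
Every point of $\Kc_{k+1}\setminus\Kc_k$ is of this type for a circle of generation $k$ or $k-1$. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:main}-{\rm(ii)} and \ref{th:ext}-{\rm(ii)}]
Write $q=k+k_0$, where $k_0$ is large. In this proof the constants may depend on $\varepsilon$ and $k_0$.

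The sequence $\rho_k=q^{-1/2}(\log q)^{-1/2-\varepsilon}$ satisfies \eqref{eq:rho}. For large $k$, item (i) gives $r\gtrsim q^{1/2}(\log q)^{-1/2-\varepsilon}$, so $q\lesssim r^2(\log r)^{1+2\varepsilon}$. By (iii),
\[
\kappa\lesssim q(\log q)^{2+3\varepsilon}\lesssim r^2(\log r)^{3+5\varepsilon}.
\]
The sequence $\rho_k=1/q$ also satisfies \eqref{eq:rho}. With this choice (ii) gives $q\lesssim1/\delta$, and (iii) gives $\kappa\lesssim\delta^{-2}|\log\delta|^{1+\varepsilon}$. Since $|K|=\kappa^2$ and $\varepsilon$ is arbitrary, both statements follow.
\end{proof}

\section{Extension along a tangent net}\label{sec:step}

This section contains the proof of Lemma \ref{lem:step}. In Subsec.\ \ref{ss:peak} we attach to each node a rational function concentrated near it. In Subsec.\ \ref{ss:def} we deform $s_k$, using the coefficients of these functions as free parameters. The parameters are chosen in Subsec.\ \ref{ss:per} so as to close the periods. Finally, in Subsec.\ \ref{ss:end} we check that the new surface follows the tangent planes.

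\subsection{Peak functions}\label{ss:peak}

Let $t_j$ be a node of $\Gamma$. Put $z_j=z(t_j)$, $N_1=\lfloor N/32\rfloor$, and
\[
\psi_j=\Big(\frac1{N_1}\sum_{a=1}^{N_1}(z/z_j)^a\Big)^{32},\qquad \varphi_j=\frac{h^{1/2}\psi_j}{t-t_j}.
\]
The rational function $\varphi_j$ has poles only at $t_j$ and $c$, and it is $O(t^{-2})$ at $\infty$. Note that $\psi_j(t_j)=1$ and $|z_j/z-1|=|t-t_j|/b$. Estimating the geometric sum both termwise and in closed form, we get
\begin{equation}\label{eq:peak}
|\varphi_j|\lesssim\Phi_j:=\max\{1,|Z|\}\,\frac{h^{1/2}}{|t-t_j|}\,\min\Big\{1,\frac h{|t-t_j|}\Big\}^{32}.
\end{equation}
Let $\Phi_\Gamma$ be the sum of the $\Phi_j$ over the nodes of $\Gamma$. The number of nodes grows very fast with the generation, but their combined effect stays under control.

\begin{lem}\label{lem:sums}
\begin{enumerate}[\rm (a)]
\item Consider a family of circles $\Gamma$ of generation $k$. If $t\notin D_\Gamma(-1)$ and $\operatorname{dist}(t,\Gamma)\ge d$ for all of them, then $\sum\Phi_\Gamma(t)\lesssim M_k^{-30}d^{-1/2}$.
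\item Let $\Gamma$ have generation $k$. On $Y_\Gamma$ we have $\Phi_\Gamma\lesssim h^{-1/2}m$, and the sum of $\Phi_{\Gamma'}$ over all other circles $\Gamma'$ of generation at most $k$ is $\lesssim h^{-1/2}$.
\item Let $t_j$ be a node of $\Gamma$. On $\gamma_j$ we have $\sum_{i\ne j}\Phi_i\lesssim h^{-1/2}$, where $i$ runs over the nodes of all generations.
\end{enumerate}
\end{lem}

\begin{proof}
(a) For each node involved, $|t-t_j|\ge\ell=Mh$ and $|Z|\le1$. Hence $\Phi_j(t)\le M^{-30}h^2|t-t_j|^{-5/2}$. The discs $\{|y-t_j|<h\}$ of one generation are pairwise disjoint, so the sum is
\[
\lesssim M^{-30}\int_{|y-t|\ge d/2}|y-t|^{-5/2}\,dA(y)\lesssim M^{-30}d^{-1/2}.
\]

(b) The nearest node of $\Gamma$ contributes $\lesssim h^{-1/2}m$. For $a\ge2$, the $a$-th nearest one is at distance $\gtrsim ah$. The remaining nodes of $\Gamma$ therefore contribute $\lesssim h^{-1/2}\max\{1,|Z|\}$. This proves the first bound.

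Let $\Gamma_0,\dots,\Gamma_k=\Gamma$ be the line of ancestors of $\Gamma$, with lengths $\ell_g$ and $h_g$. A point $t\in Y_\Gamma$ lies in all their collars. It is at distance at least $\ell_g\ge\ell$ from the circles of generation $g$ other than $\Gamma_g$. By (a), the circles outside the line contribute $\lesssim\sum_gM_g^{-30}\ell^{-1/2}\le\ell^{-1/2}$.

Now let $g<k$. If $\Gamma_{g+1}$ is a small child, then $\Phi_{\Gamma_g}(t)\lesssim h_g^{-1/2}M_g$ and $\ell_{g+1}=h_g/M_g$. If it is central, then $\Phi_{\Gamma_g}(t)\lesssim h_g^{-1/2}M_g^{1/2}$ and $\ell_{g+1}\le h_g$. In both cases \eqref{eq:ell} gives
\[
\Phi_{\Gamma_g}(t)\lesssim(M_g/\ell_{g+1})^{1/2}\le M_0^{-(k-g-1)/2}h^{-1/2},
\]
and we sum over $g$.

(c) Let $k$ be the generation of $\Gamma$. The nodes of generation at most $k$ were estimated in the proof of (b). The later circles are at distance $\gtrsim h/\Lambda_k$ from $\gamma_j$. By (a) they contribute $\lesssim\sum_{g>k}M_g^{-30}(\Lambda_k/h)^{1/2}\le h^{-1/2}$.
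\end{proof}

\subsection{The deformation}\label{ss:def}

We now assume the hypotheses of Lemma \ref{lem:step}. Parameters without an index refer to generation $k$. Conditions (B$_g$) imply that
\begin{equation}\label{eq:old}
|s_k-s_g|=o(1)|s_g|\quad\text{on }\Kc_g,\qquad g\le k.
\end{equation}

Let $\Gamma$ have generation $k$, and set $S=(\ell/\rho)^{1/2}s_k$. Since $dt=-\ell z^{-1}dw$,
\begin{equation}\label{eq:dX}
dX_k=-\rho\Re\big(Q(S)z^{-1}dw\big)=-\sigma\Re\big(Q(S)z^{-1}d\tau\big).
\end{equation}
Along $\Gamma$, where $w=iy$, take the sign given by (A$_k$) and define
\[
e=\pm\frac{X_k}{|X_k|},\qquad f=|\Pi(e)S|,\qquad U=\frac{\Pi(e)S}{f},\qquad \lambda=\Big(\frac{R_{k+1}^2-|X_k|^2}{\rho^2}\Big)^{1/4}.
\]
By (A$_k$) and \eqref{eq:frame},
\begin{equation}\label{eq:SU}
\nu(U)=e,\qquad f\asymp1,\qquad S=fU+O(\rho),\qquad 1/2\le\lambda^4\le3/2.
\end{equation}

The first two $y$-derivatives of $U$ and $\lambda$ are $O(1)$. For $U$ this follows from Cauchy's estimates for $S$. For $\lambda$, fix $y_0$. On the disc $|w-iy_0|\le1$, the holomorphic function $\langle X_k(iy_0),Q(S)\rangle z^{-1}$ is $O(\rho)$ by (A$_k$), and hence so is its derivative at $iy_0$. By \eqref{eq:dX}, the first two $y$-derivatives of $|X_k|^2$ are $O(\rho^2)$, as needed. The same bound shows that
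\begin{equation}\label{eq:collar}
|X_k|^2=R_k^2+O(\rho^2)\quad\text{on the collar of }\Gamma.
\end{equation}

Fix an even Schwartz function $\chi$ on $\R$ of integral $1$ whose Fourier transform is supported in $[-1,1]$. Let $\af$ and $\bfr$ be the convolutions of $\lambda U$ and $\lambda z\hat U$ with $\sqrt M\chi(\sqrt My)$. They are Laurent polynomials in $z$ with exponents in $[-n\sqrt M,n\sqrt M]$. They satisfy
\begin{equation}\label{eq:ab}
\begin{gathered}
\af=\lambda U+O(1/M),\qquad \bfr=\lambda z\hat U+O(1/M)\qquad\text{on }\Gamma,\\
|\af|+|\bfr|+|\partial_w\af|+|\partial_w\bfr|\lesssim e^{\sqrt M|\Re w|}\qquad\text{for all }w.
\end{gathered}
\end{equation}
The first line follows from Taylor's formula. The second holds on $\Gamma$, and then everywhere by the maximum principle. The main term of the deformation is
\begin{equation}\label{eq:E}
E_\Gamma=\Big(\frac\rho\ell\Big)^{1/2}\Big(\Lambda Z\,\af+\frac{\bfr}{\sinh\tau}\Big).
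\end{equation}
This is a rational function of $t$, with poles only at $c$ and at the nodes of $\Gamma$, and it is $O(t^{-2})$ at $\infty$.

The first summand in \eqref{eq:E} produces the winding sheet, and the second one prevents branch points. By \eqref{eq:frame}, the velocity normal to the sphere is governed by their product. For this reason the second summand has to decay where the first one grows, which it can do thanks to its poles.

Outside $D_\Gamma(-1)$ put $x=\operatorname{dist}(t,\Gamma)/\ell\ge1$. Then $e^{|\Re w|}=(1+x/n)^n\ge1+x$, so \eqref{eq:ab} gives $|E_\Gamma|\lesssim\ell^{-1/2}(1+x)^{-M/2}$. The nearest node alone gives $\Phi_\Gamma\ge\ell^{-1/2}(2Mx)^{-33}$. As $M$ is large,
\begin{equation}\label{eq:Efar}
|E_\Gamma|\lesssim\Phi_\Gamma\quad\text{outside }D_\Gamma(-1).
\end{equation}

Set $\vartheta=\rho\Lambda^{-1/2}$, so that $L/M\le\vartheta=o(\rho)$. Let $\epsilon_j=\vartheta\sqrt\sigma$ for the nodes of generation $k$, and $\epsilon_j=\rho^{20}$ for the earlier ones. For any family $\xi=(\xi_j)$ of vectors in $\C^2$, indexed by all these nodes and with $|\xi_j|\le\epsilon_j$, define
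\[
s^\xi=s_k+\sum_\Gamma E_\Gamma+\sum_j\xi_j\varphi_j,
\]
where $\Gamma$ runs over generation $k$. This map is holomorphic on $\Wc_{k+1}$.

\begin{lem}\label{lem:model}
For every such $\xi$ we have $|s^\xi-s_k|\le\rho^{10}|s_k|$ on $\Kc_k$. If $\Gamma$ has generation $k$ and $S^\xi=(\ell/\rho)^{1/2}s^\xi$, then on $Y_\Gamma$
\begin{align}
S^\xi&=S+O\big(\Lambda e^{\Re\tau/2}+\vartheta\big)&&\text{if }\Re\tau\le-\Lambda,\label{eq:I}\\
S^\xi&=(f+\Lambda\lambda Z)\,U+\frac{\lambda z_j}{\sinh\tau}\,\hat U+O(\rho+\vartheta m)&&\text{if }\Re\tau\ge-\Lambda.\label{eq:II}
\end{align}
Here $f$, $\lambda$, and $U$ are evaluated at the nearest node $t_j$. Moreover, $s^\xi$ is a spinor on $\Wc_{k+1}$, and {\rm (C$_k$)} and {\rm (E$_k$)} hold for $s_{k+1}=s^\xi$.
\end{lem}

\begin{proof}
Let $t\in Y_{\Gamma'}\cap\Kc_{g+1}$, where $\Gamma'$ has generation $g<k$ and length $\ell'$. By \eqref{eq:ell}, $t$ is at distance $\gtrsim\ell'/M_g^2$ from all circles of generation greater than $g$. Lemma \ref{lem:sums} and \eqref{eq:Efar} give
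\[
|s^\xi-s_k|(t)\lesssim\big(M^{-30}M_g+\rho^{20}M_g^{3/2}\big)\ell'^{-1/2}\lesssim\rho^{17}\ell'^{-1/2}.
\]
On the other hand, $|s_k(t)|\ge\rho\,\ell'^{-1/2}$ by (C$_g$) and \eqref{eq:old}. Thus $|s^\xi-s_k|\lesssim\rho^{16}|s_k|$ on $\Kc_k\setminus\Kc_0^\circ$. When $k=0$ this bound comes directly from Lemma \ref{lem:sums}-(a). It extends to $\Kc_0$ by the maximum principle for $t(s^\xi-s_k)$, because $|ts_k|\asymp\sqrt{\rho_0}$ there. The first assertion follows.

Now let $t\in Y_\Gamma$. By Lemma \ref{lem:sums}, the other circles of generation $k$ contribute $O(M^{-30}\ell^{-1/2})$ to $s^\xi-s_k$, the earlier nodes contribute $O(\rho^{20}h^{-1/2})$, and the terms $\xi_j\varphi_j$ of $\Gamma$ contribute $O(\vartheta\sqrt\sigma h^{-1/2}m)$. Since $\sigma/h=\rho/\ell$,
\[
S^\xi=S+\Lambda Z\af+\bfr/\sinh\tau+O(\vartheta m).
\]
Together with \eqref{eq:ab}, this gives \eqref{eq:I}. If $\Re\tau\ge-\Lambda$, then $|w-w(t_j)|\lesssim L/M\le\vartheta$. Replacing $S$, $\af$, and $\bfr$ by their values at $t_j$ and using \eqref{eq:SU} and \eqref{eq:ab}, we obtain \eqref{eq:II}.

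Call $A=f+\Lambda\lambda Z$ and $B=\lambda z_j/\sinh\tau$. Clearly $|A|+|B|\lesssim m$. If $|\tau-\tau_j|\le1$, then $|A|\gtrsim\Lambda$ and $|B|\gtrsim|\tau-\tau_j|^{-1}$. Otherwise $|A|\gtrsim m$, unless $\Lambda|Z|\asymp1$, in which case $m\asymp1$ and $|B|\gtrsim1/\Lambda$. In all cases $|A|+|B|\gtrsim m/\Lambda$, which dominates the error in \eqref{eq:II}. In the range of \eqref{eq:I} we have $m\asymp1$ and $S^\xi=S+o(1)$. This proves (C$_k$) and shows that $s^\xi$ is a spinor.

Finally, put $v=(t-t_j)/h$ and let $\pm$ be the sign of $Z(t_j)$. Then $\tau-\tau_j=-N\log(1+z_jv/N)$, and so
\begin{equation}\label{eq:sinh}
\frac{z_j}{\sinh\tau}=\mp\frac1v+O(1/N+|v|)\qquad\text{for }|v|\le1.
\end{equation}
Hence \eqref{eq:II} gives (E$_k$), with
\begin{equation}\label{eq:alphabeta}
\alpha_j=\mp\lambda\hat U,\qquad \beta_j=(f\pm\Lambda\lambda)U.\qedhere
\end{equation}
\end{proof}

\subsection{The period problem}\label{ss:per}

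\begin{lem}\label{lem:per}
There is $\xi$, with $|\xi_j|\le\epsilon_j$ for all $j$, such that $s^\xi$ is exact on $\Wc_{k+1}$.
\end{lem}

\begin{proof}
The complement of $\Wc_{k+1}$ consists of one disc centered at $0$ and one disc centered at each node of generation at most $k$. The loop $\gamma_j$ surrounds $t_j$, and any other center that it surrounds is a node of later generation. These loops therefore generate the first homology of $\Wc_{k+1}$, and we must solve
\[
P_j(\xi):=\Re\oint_{\gamma_j}Q(s^\xi)\,dt=0\quad\text{for all }j.
\]

Fix a node $t_j$ on a circle $\Gamma$ of generation $g\le k$. Let $h$ be the length attached to this circle and $v=(t-t_j)/h$, so that $|v|=1/\Lambda_g$ on $\gamma_j$. Put $s^\flat=s_k$ if $g<k$, and $s^\flat=s_k+E_\Gamma$ if $g=k$. On $\gamma_j$ we have
\begin{equation}\label{eq:split}
s^\xi=s^\flat+\xi_j\varphi_j+O(\epsilon_jh^{-1/2}).
\end{equation}
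If $g=k$, this follows from Lemma \ref{lem:sums}-(a),(c) and \eqref{eq:Efar}. If $g<k$, the nodes of generation less than $k$ are handled by (c). All the terms of generation $k$ add up to $O(M^{-30}(\Lambda_g/h)^{1/2})$ by (a), which is small enough.

By (E$_g$), \eqref{eq:old}, and \eqref{eq:split},
\[
s^\flat=(\sigma_g/h)^{1/2}\big(\beta_j+\alpha_j/v+o(\Lambda_g)\big)\quad\text{on }\gamma_j.
\]
Also $\varphi_j=h^{-1/2}\psi_j/v$, where $\psi_j=1+O(|v|)$ is holomorphic in $|v|\le1$. Therefore
\[
\oint_{\gamma_j}Q(s^\flat,\xi_j\varphi_j)\,dt=\sqrt{\sigma_g}\,\big(2\pi i\,Q(\beta_j,\xi_j)+o(\Lambda_g\epsilon_j)\big).
\]
The loop has length $2\pi h/\Lambda_g$. Hence the other terms of $Q(s^\xi)-Q(s^\flat)$ contribute $O(\sqrt{\sigma_g}\epsilon_j+\Lambda_g\epsilon_j^2)=o(\sqrt{\sigma_g}\Lambda_g\epsilon_j)$ to the period.

It remains to estimate the real period of $Q(s^\flat)dt$. It vanishes if $g<k$, because $s_k$ is exact. If $g=k$, the only singularity of $s^\flat$ inside $\gamma_j$ is a simple pole at $t_j$. By \eqref{eq:SU}, \eqref{eq:ab}, and \eqref{eq:sinh}, its Laurent expansion is
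\[
(h/\sigma)^{1/2}s^\flat=\frac{\alpha_j+O(1/M)}{v}+\big(\beta_j+O(\rho)\big)+\cdots.
\]
By \eqref{eq:alphabeta}, $Q(\alpha_j,\beta_j)$ is a real multiple of $\nu(U)$, so it gives no real period. The real period is thus $O(\sigma\rho)$. This is $o(\sqrt\sigma\Lambda\epsilon_j)$, since $\sqrt\sigma\Lambda\epsilon_j=\sigma\rho\Lambda^{1/2}$.

We have proved that, uniformly in $\xi$,
\[
\sigma_g^{-1/2}P_j(\xi)=\Re\big(4\pi i\,Q(\beta_j,\xi_j)\big)+o(\Lambda_g\epsilon_j).
\]
For $a,a'\in\C$ we have $Q(\beta_j,a\beta_j+a'\hat\beta_j)=aQ(\beta_j)+a'|\beta_j|^2\nu(\beta_j)$. So the real linear map in the last display is onto $\R^3$, and it has a right inverse $I_j$ of norm $O(1/\Lambda_g)$. The continuous map
\[
(\xi_j)\longmapsto\big(\xi_j-\sigma_g^{-1/2}I_jP_j(\xi)\big)
\]
sends the finite product of the balls $\{\xi_j\in I_j(\R^3):|\xi_j|\le\epsilon_j\}$ into itself. Brouwer's theorem provides a fixed point, and there all the $P_j$ vanish.
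\end{proof}

\subsection{Proof of Lemma \ref{lem:step}}\label{ss:end}

Let $s_{k+1}=s^\xi$ be given by Lemma \ref{lem:per}. In view of Lemma \ref{lem:model}, we have to check the second part of (B$_k$), (D$_k$), and (A$_{k+1}$).

By (C$_g$), \eqref{eq:old}, and \eqref{eq:path}, an access path in $\Kc_{g+1}$ of generation $g<k$ has $X_k$-length $\lesssim\sigma_gM_g=\rho_g$. Concatenating such paths, we join any point of $\Kc_k$ to $\infty$ by a path in $\Kc_k$ of length $\lesssim k+1\le\rho^{-2}$. Hence $|X_{k+1}-X_k|\lesssim\rho^8$ on $\Kc_k$, and (B$_k$) holds.

Fix $\Gamma$ of generation $k$, and note that \eqref{eq:dX} holds for $X_{k+1}$ with $S^\xi$ in place of $S$. Integrating \eqref{eq:I} from $\{\Re w=-1\}$, we find that
\begin{equation}\label{eq:XI}
|X_{k+1}-X_k|\lesssim\rho^7+\sigma\Lambda+\rho\vartheta=o(\rho^2)\qquad\text{on }Y_\Gamma\cap\{\Re\tau\le-\Lambda\}.
\end{equation}
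Together with \eqref{eq:collar}, this gives (D$_k$) on that set.

Let now $t\in Y_\Gamma$ have $\Re\tau\ge-\Lambda$ and nearest node $t_j$. Put $x_j=X_k(t_j)$, so that $\nu(U)=\pm x_j/|x_j|$. By \eqref{eq:XI}, $X_{k+1}=x_j+o(\rho^2)$ at the point where the access path of $t$ meets $\{\Re\tau=-\Lambda\}$. We integrate from there, using \eqref{eq:frame}, \eqref{eq:path}, and \eqref{eq:II}. With $A$ and $B$ as in the proof of Lemma \ref{lem:model}, we have $|AB|\lesssim\Lambda(1+|\tau-\tau_j|^{-1})$ and
\[
\langle Q(S^\xi),\nu(U)\rangle=2AB+O(\rho m+\vartheta m^2).
\]
Consequently,
\begin{equation}\label{eq:net}
|\langle X_{k+1}(t)-x_j,x_j\rangle|\lesssim\sigma\big(\Lambda L+\rho\sqrt M+\vartheta M\big)+o(\rho^2)=o(\rho^2).
\end{equation}
This is the tangent net property: the new piece lies within $o(\rho^2)$ of the union of the planes $x_j+x_j^\perp$.

In the same way,
\[
\frac{Q(S^\xi)}{z}=\lambda^2\Big(\frac{\Lambda^2Z^2}{z_j}Q(U)+\frac{z_j}{(\tau-\tau_j)^2}Q(\hat U)\Big)+O(\Lambda m+\vartheta m^2),
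\]
which integrates to
\begin{equation}\label{eq:tang}
X_{k+1}(t)-x_j=-\sigma\lambda^2\Re\Big(\frac{\Lambda^2Z^2}{2z_j}Q(U)-\frac{z_j}{\tau-\tau_j}Q(\hat U)\Big)+o(\rho).
\end{equation}
This vector is $O(\rho)$, so \eqref{eq:net} completes the proof of (D$_k$).

Finally, suppose that $t$ lies in the collar of a child $\Gamma'$ of $\Gamma$, with coordinate $w'$ and length $\ell'$. We use \eqref{eq:frame}, \eqref{eq:II}, and \eqref{eq:tang}, and write $\sim$ for equality up to a factor $1+o(1)$.

\noindent$\bullet$ If $\Gamma'$ is central, then $\Lambda^2|Z|^2=2Me^{2\Re w'}$. Hence
\[
\ell'|s_{k+1}|^2\sim2\lambda^2\rho e^{2\Re w'},\quad |X_{k+1}-x_j|\sim\lambda^2\rho e^{2\Re w'},\quad |\nu(s_{k+1})-\nu(U)|=o(\rho).
\]
\noindent$\bullet$ If $\Gamma'$ is small, then $|\tau-\tau_j|\sim e^{-\Re w'}/M$. Hence
\[
\ell'|s_{k+1}|^2\sim\lambda^2\rho e^{2\Re w'},\quad |X_{k+1}-x_j|\sim\lambda^2\rho e^{\Re w'},\quad |\nu(s_{k+1})+\nu(U)|=o(\rho).
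\]
In both cases $\rho/20\le\ell'|s_{k+1}|^2\le20\rho$ and $|X_{k+1}-x_j|\le10\rho$. As $|x_j|\ge1/2$, the unit vectors $X_{k+1}/|X_{k+1}|$ and $x_j/|x_j|$ differ by at most $40\rho$. Since $\rho/2\le\rho_{k+1}\le\rho$, the collar conditions of (A$_{k+1}$) follow. On $\Gamma'$ itself, \eqref{eq:net}, Pythagoras' theorem, and the definition of $\lambda$ give
\[
|X_{k+1}|^2=|x_j|^2+\lambda^4\rho^2+o(\rho^2)=R_{k+1}^2+o(\rho^2).
\]
This is the remaining part of (A$_{k+1}$). \qed

\section{Minimal surfaces with slowly growing curvature}\label{sec:lower}

We turn to the lower bounds. The notation of Subsec.\ \ref{ss:tree} is no longer in force. We denote by $d$ the intrinsic distance, by $B_R(p)$ the open intrinsic balls, and by $C$ absolute constants. Theorem \ref{th:main}-(i) is the case $G(r)\asymp r^2\log r$ of the following criterion.

\begin{thm}\label{th:lower}
Let $G\colon[0,\infty)\to[2,\infty)$ be nondecreasing, with
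\[
\int_0^\infty\frac{dr}{\sqrt{G(r)\log G(r)}}=\infty.
\]
Then every complete minimal immersion $X\colon\Sigma\to\R^3$ with $\kappa\le G(r)$ is unbounded.
\end{thm}

We shall use two known facts about a complete minimal surface $\Sigma$ in $\R^3$.
\begin{itemize}
\item (Cheng and Yau \cite{CY}.) If $K\ge-1$ on $B_1(p)$ and $u$ is positive and harmonic there, then $|\nabla u(p)|\le C_0u(p)$, where $C_0\ge1$ is absolute.
\item (Schoen \cite{S}.) If $B_s(p)$ is two-sided and stable, then $\kappa\le C/s$ on $B_{s/2}(p)$. This applies when a component of the unit normal has no zeros in $B_s(p)$.
\end{itemize}
A {\em height function} on $\Sigma$ is a function $u=\mathrm{const}-\langle X,e\rangle$, where $e$ is a unit vector. For such functions the first estimate can be greatly improved wherever $u$ is small.

\begin{lem}\label{lem:grad}
Let $X\colon\Sigma\to\R^3$ be a complete minimal immersion, let $u$ be a height function, and let $R\ge2$. If $\kappa\le1$ and $u>0$ on $B_R(p)$, then
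\[
|\nabla u(p)|\le C\,u(p)\,R^{\,Cu(p)-1}.
\]
\end{lem}

Letting $R\to\infty$, one recovers Xavier's theorem \cite{X} that a complete minimal surface of bounded curvature in a half-space is a plane.

\begin{proof}
We may pass to the universal covering. Write $d=d(p,\cdot)$. Then $d^2$ is smooth, since $K\le0$. Put
\[
\epsilon=\frac1{2C_0},\qquad \mu=\frac{2\log R}{\epsilon},\qquad D=\frac{(R-1)^2-d^2}{R}.
\]
If $u(p)\ge\epsilon/2$, the claim follows from the Cheng--Yau estimate. So assume that $u(p)<\epsilon/2$.

On the compact set $F=\{D\ge0,\ u\le\epsilon\}$ we have $|\nabla u|\le1/2$. Write $|\nabla u|=\sin\theta$ with $0\le\theta\le\pi/6$, and set $g=\tan(\theta/2)$. Then $g\le|\nabla u|\le2g$. Locally, $g$ is the modulus of a stereographic projection of the Gauss map, so $\log g$ is harmonic where $g>0$. Since $D(p)\ge R/4$, it is enough to prove that
\[
W:=\frac{gD}{u}\,e^{-\mu u}\le C\quad\text{on }F.
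\]
Let $y$ be a maximum point of $W$ on $F$, and let $g_0$, $D_0$, $u_0$ be the values at $y$. If $u_0\ge\epsilon/2$, then $W(y)\le2/\epsilon$. We may thus suppose that $u_0<\epsilon/2$ and $g_0,D_0>0$. Set
\[
h=\min\{u_0,1/\mu\},\qquad s=\min\{D_0/4,\ h/(20g_0)\}.
\]

Follow a geodesic of length less than $s$ issuing from $y$. Along it $D\ge D_0/2$, because $|\nabla D|\le2$. As long as $|u-u_0|\le h/2$, the geodesic stays in $F$, and $W\le W(y)$ gives $g\le3e^{1/2}g_0<5g_0$. Then $|\nabla u|<10g_0$, which forces $|u-u_0|<h/2$. By continuity, $B_s(y)\subset F$. In particular, the component of the normal along $e$ has no zeros in $B_s(y)$, and Schoen's estimate gives $\kappa\le C/s$ on $B_{s/2}(y)$.

Along the geodesic from $p$ to $y$ we have $(\Delta d)'+(\Delta d)^2=\kappa^2$. Riccati comparison on its final segment of length $\min\{d(y),s/2\}$ yields $d\,\Delta d\le C(1+d/s)$ at $y$. Hence $\Delta D(y)\ge-C/s$, and this also holds if $y=p$. Since $u$ and $\log g$ are harmonic, at $y$ we get
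\[
0\ge\Delta\log W=\frac{\Delta D}{D}-\frac{|\nabla D|^2}{D^2}+\frac{|\nabla u|^2}{u^2}\ge\frac{g_0^2}{u_0^2}-\frac{C}{D_0^2}-\frac{Cg_0}{hD_0}.
\]
It follows that $g_0D_0/u_0\le C(1+u_0/h)\le C(1+\mu u_0)$. Therefore $W(y)\le C(1+\mu u_0)e^{-\mu u_0}\le C$.
\end{proof}

The next lemma is a converse to the construction of Sec.\ \ref{sec:step}. It says that a curvature bound forces a definite speed of escape.

\begin{lem}\label{lem:escape}
There are absolute constants $a_0,c_0\in(0,1)$ with the following property. For $0<a\le a_0$ put
\[
\eta=\eta(a)=c_0\sqrt{a/\log(1/a)},\qquad \rho=\eta/c_0^2.
\]
Let $X\colon\Sigma\to\R^3$ be a complete minimal immersion with $1/2\le|X(p)|\le1$ and $\kappa\le1/a$ on $B_\rho(p)$. Then some $q\in B_\rho(p)$ satisfies
\[
|X(q)|^2>|X(p)|^2+\eta\,d(p,q).
\]
\end{lem}

\begin{proof}
Suppose not, and put $x=X(p)$. The height function
\[
u=\frac{\eta\rho-2\langle x,X-x\rangle}{2|x|}
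\]
then satisfies $u(p)\le\eta\rho=a/\log(1/a)$ and
\begin{equation}\label{eq:above}
2|x|\,u>|X-x|^2\quad\text{on }B_\rho(p).
\end{equation}

Consider a point of $B_{\rho/2}(p)$ where $u\le2\eta\rho$. Apply Lemma \ref{lem:grad} at this point to $X/a$, with $R=\rho/(2a)$. If $a_0$ is small, then $2\le R\le1/a$, and so $R^{Cu/a}\le e^{2C}$. We obtain $|\nabla u|\le C_1\eta$, with a constant $C_1\ge2$ which does not depend on $c_0$. By continuity along geodesics from $p$,
\[
u\le2\eta\rho\quad\text{and}\quad|\nabla u|\le C_1\eta\le1/2\qquad\text{on }B_{\rho/C_1}(p).
\]

Take a unit vector $e'$ orthogonal to $x$. On this ball, $|\nabla\langle X,e'\rangle|^2\ge1-|\nabla u|^2\ge1/4$. Follow the gradient line of $\langle X,e'\rangle$ from $p$ for a length $\rho/(2C_1)$. At its endpoint, $|X-x|\ge\rho/(4C_1)$. Now \eqref{eq:above} gives $\rho^2/(16C_1^2)<4\eta\rho$, that is, $c_0>1/(8C_1)$. We reach a contradiction by choosing $c_0=1/(8C_1)$ and then $a_0$ small.
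\end{proof}

\begin{proof}[Proof of Theorem \ref{th:lower}]
Suppose that $X$ is bounded. After a translation and a dilation, we may assume that $1/2\le|X|\le1$. We may also replace $G$ by its maximum with a large constant. Neither change affects the divergence of the integral. So we can assume that, for every $r\ge0$, the number $a(r)=1/G(r+1)$ is at most $a_0$ and its associated radius $\rho$ is at most $1$.

By completeness and the hypothesis on $G$, the function
\[
|X|^2-\int_0^r\eta(a(x))\,dx
\]
attains its maximum at some $p\in\Sigma$. The integrand is nonincreasing, and therefore
\[
|X(q)|^2\le|X(p)|^2+\eta\big(a(r(p))\big)\,d(p,q)\quad\text{for all }q\in\Sigma.
\]
Since $\kappa\le1/a(r(p))$ on $B_1(p)$, this contradicts Lemma \ref{lem:escape}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ext}-{\rm(i)}]
Suppose that such an immersion $X$ exists, and put $v=1-|X|^2\asymp\delta$. By properness and the assumed bound, there is $c>0$ such that, for all small $x>0$,
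\[
\kappa\le1/a(x)\quad\text{on }\{v\ge x/2\},\qquad\text{where }a(x)=c\,x^2|\log x|^{3+\varepsilon/2}.
\]
Near $0$, the function $\eta(a(x))$ is increasing and comparable to $x|\log x|^{1+\varepsilon/4}$. Hence $H(x)=\int_0^xdy/\eta(a(y))$ is finite.

Choose $p_0$ with $v(p_0)$ small. By completeness, $H(v)+d(p_0,\cdot)$ attains its minimum over the closed set $\{v\le v(p_0)\}$ at some point $p$. Let $\eta$ and $\rho$ be the numbers associated with $a=a(v(p))$. If $v(q)<v(p)$, then
\[
\frac{v(p)-v(q)}{\eta}\le H(v(p))-H(v(q))\le d(p,q).
\]
Thus $|X(q)|^2\le|X(p)|^2+\eta\,d(p,q)$ for all $q\in\Sigma$. On $B_\rho(p)$ this gives $v\ge v(p)-\eta\rho\ge v(p)/2$, so $\kappa\le1/a$ there. This again contradicts Lemma \ref{lem:escape}.
\end{proof}

\end{document}
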